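\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\def\RR{\mathbb{R}}
\def\CC{\mathbb{C}}
\def\ZZ{\mathbb{Z}}
\def\cA{\mathcal{A}}
\def\cG{\mathcal{G}}
\def\eps{\varepsilon}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Lef}{Lef}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\pagestyle{plain}

\title{Quadratic growth of positive hyperbolic orbits and Birkhoff sections for Reeb flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a Reeb flow with more than two simple periodic orbits on a closed connected three-manifold. We show that the number of simple orbits of period at most $T$ whose return maps have positive real eigenvalues grows at least like $T^2$. No nondegeneracy is assumed. For a nondegenerate flow these orbits are positive hyperbolic, and the quadratic bound is optimal. The main step is to show that every Reeb flow on a closed three-manifold has a Birkhoff section. The two-or-infinity conjecture and Hryniewicz's quadratic growth conjecture follow.
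\end{abstract}

\maketitle

\section{Introduction and main results}

Every Reeb flow on a closed three-manifold has a periodic orbit, by Taubes~\cite{Tau1}, and in fact two simple ones, by Cristofaro-Gardiner and Hutchings~\cite{CH}. The two-or-infinity conjecture predicts that on a connected manifold a third simple orbit forces infinitely many. It was proved for nondegenerate flows by Colin, Dehornoy and Rechtman~\cite{CDR}, and for contact structures with torsion first Chern class by Cristofaro-Gardiner, Hryniewicz, Hutchings and Liu~\cite{CHHL}. Hryniewicz conjectured moreover that the number of orbits then grows with exponent at least two; see \cite[Conjecture~1.7]{Alb}. Albach~\cite{Alb} proved this for reversible Finsler geodesic flows on $S^2$.

Cristofaro-Gardiner, Hutchings and Pomerleano~\cite{CHP} asked whether a nondegenerate flow with a third simple orbit has a simple positive hyperbolic orbit. Shibata~\cite{Shi} recently proved that it has at least one. Asaoka and Shibata~\cite[Theorem~1.1]{AS} obtained infinitely many when the flow is strongly nondegenerate, that is, when in addition all stable and unstable manifolds meet transversally.

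Here we remove the transversality hypothesis from their theorem and replace ``infinitely many'' by the optimal growth rate. If the eigenvalue $1$ is allowed, the result holds for all Reeb flows, and so it contains both conjectures above.

The proof reduces the flow to a surface map by means of a Birkhoff section. Such sections were known to exist for strongly nondegenerate flows~\cite{CM}, for nondegenerate flows whose Liouville measure is approximated by periodic orbits~\cite{CDHR}, and for special classes such as convex energy levels~\cite{HWZ} and Riemannian geodesic flows of closed orientable surfaces~\cite{AM}. Their existence for all nondegenerate flows was conjectured in~\cite{CDR}. We construct them for every Reeb flow. As in \cite{CDHR}, we use the Schwartzman--Fried--Sullivan criterion. It shows that the only obstruction is an invariant measure which is null-homologous in the complement of every finite set of periodic orbits. Holomorphic curves confine such a measure to the periodic orbits of bounded period. An inequality between action and linking then excludes it.

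Several ideas are taken from earlier work. The holomorphic curves are limits of the curves counted by the $U$-map of embedded contact homology. Such limits appear in~\cite{CH}, and $U$-curves are used as transverse surfaces in~\cite{CDR}. The relation between action and linking is due to Bechara Senior, Hryniewicz and Salom\~ao~\cite{BHS}. Hutchings~\cite{Hu3} obtained an inequality of the kind we need by inflating the contact form and applying a Weyl law, in the spirit of \cite{CHR,Iri}. He treats a transverse surface near whose boundary the flow is a rigid rotation. We inflate the boundary orbits themselves into solid tori, which requires neither assumption. On surfaces we use annular covers as in Le Calvez~\cite{LeC2}, and we detect positive eigenvalues by horseshoes and the fixed point index as in~\cite{AS}.

Section~2 treats surface maps and Section~3 constructs Birkhoff sections. Section~4 deduces the main theorem, and Section~5 shows that it is sharp.

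\subsection{Main results for Reeb flows}
Throughout, $M$ is a closed connected three-manifold with a smooth contact form $\lambda$, Reeb vector field $R$ and flow $\phi^t$. We put $\vol(\lambda)=\int_M\lambda\wedge d\lambda$ and write $\cA(\gamma)$ for the period of a simple periodic orbit $\gamma$. We call $\gamma$ \emph{positive} if its linearized return map has positive real eigenvalues, or equivalently trace at least $2$. Thus a positive orbit is positive hyperbolic or has the eigenvalue $1$. The flow is \emph{nondegenerate} if no iterate of a periodic orbit has the eigenvalue $1$.

Let $N(T)$ be the number of simple periodic orbits of period at most $T$, and $N_+(T)$ the number of positive ones among them. Both may be infinite.

\begin{thm}\label{thm:main}
If $R$ has at least three simple periodic orbits, then there is $c>0$ such that $N_+(T)\ge cT^2$ for all sufficiently large $T$.
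\end{thm}

\begin{cor}\label{cor:main}
If $R$ is nondegenerate and has at least three simple periodic orbits, then there is $c>0$ such that, for all large $T$, it has at least $cT^2$ simple positive hyperbolic orbits of period at most $T$.
\end{cor}

The Hopf flow shows that nondegeneracy cannot be dropped from the corollary. Theorem~\ref{thm:main} and \cite{CH} give the two conjectures.

\begin{cor}
Every Reeb flow on a closed connected three-manifold either has exactly two simple periodic orbits or satisfies $\liminf_{T\to\infty}N(T)/T^2>0$.
\end{cor}

The order $T^2$ cannot be improved in any of these statements.

\begin{thm}\label{thm:sharp}
There are a nondegenerate contact form on $S^3$ with infinitely many simple periodic orbits and a constant $C$ such that $N(T)\le CT^2$ for all $T>0$.
\end{thm}

\subsection{Main result for Birkhoff sections}
A \emph{Birkhoff section} is a compact immersed surface which meets every orbit in bounded time, whose boundary covers periodic orbits, and whose interior is embedded and transverse to $R$. It is \emph{$\partial$-strong} if along each boundary orbit it defines a global section of the linearized flow on the torus of normal directions.

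\begin{thm}\label{thm:section}
Every Reeb flow on a closed connected three-manifold has a $\partial$-strong Birkhoff section.
\end{thm}

\subsection{Main result for area-preserving maps}
An orbit of minimal period $k$ of an area-preserving surface map $f$ is called \emph{positive} if $df^k$ has positive real eigenvalues along it.

\begin{thm}\label{thm:surface}
Let $\Sigma$ be a compact connected oriented surface with nonempty boundary and $\chi(\Sigma)<0$. Let $\lambda$ be a smooth $1$-form on $\Sigma$ with $d\lambda>0$ on $\Int\Sigma$, and let $f$ be a smooth diffeomorphism of $\Sigma$ such that $f^*\lambda-\lambda$ is exact. Then there is $c>0$ such that, for all large $n$, the map $f$ has at least $cn^2$ positive orbits of period at most $n$ in $\Int\Sigma$.
\end{thm}

\section{Proof of Theorem~\ref{thm:surface}}

We give two sufficient conditions for the conclusion. We then study the maps which satisfy neither, even after periodic orbits are blown up. Standard facts on mapping classes are taken from \cite{FLP,FM}.

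\subsection{Positive entropy}

\begin{lemma}\label{lem:entropy}
Theorem~\ref{thm:surface} holds if $f$ has positive topological entropy.
\end{lemma}

\begin{proof}[\bf Proof of Lemma~\ref{lem:entropy}]
An ergodic measure of positive entropy gives no mass to $\partial\Sigma$. Katok's theorem~\cite{Kat}, applied to an extension of $f$ to a closed surface, gives a hyperbolic periodic orbit in $\Int\Sigma$ with a transverse homoclinic orbit. Hence $\Int\Sigma$ contains a hyperbolic Cantor set on which $f$ is conjugate to the edge shift of a strongly connected finite graph which is not a cycle.

Orient the unstable bundle continuously over this set. After recoding, whether $df$ preserves this orientation depends only on the current edge. Take two distinct first-return loops $w_1,w_2$ at one vertex. The words $w_1^{2i}w_2^{2j}$ with $i,j\ge1$ define distinct orbits, of minimal period $2i|w_1|+2j|w_2|$. All of them are positive hyperbolic.
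\end{proof}

\subsection{Twisted curves and the index argument}
Give $\Sigma$ a hyperbolic metric with geodesic boundary. The closure $D$ of its universal cover $\widetilde\Sigma$ in the compactified hyperbolic plane is a closed disk. Lifts of homeomorphisms of $\Sigma$ extend to $D$, and their action on the limit set does not change under isotopy. Let $\cG$ be the group of pairs $(j,F)$, where $j\in\ZZ$ and $F$ is a lift of $f^j$. It acts on $D$.

Let $\gamma$ be a simple closed geodesic, possibly a boundary component. Let $\sigma$ be a primitive deck transformation along a lift $\tilde\gamma$, with fixed points $\sigma^\pm\in\partial D$. Then $D\setminus\{\sigma^\pm\}$ is a strip, and its quotient $A$ by $\sigma$ is a closed annulus whose interior covers $\Int\Sigma$. Let $\cG_\gamma\subset\cG$ be the subgroup fixing both $\sigma^+$ and $\sigma^-$. Its elements commute with $\sigma$, so they have a translation number on each boundary line of the strip. We call $\gamma$ \emph{twisted} if these two numbers differ for some element of $\cG_\gamma$.

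We use the topological Poincar\'e--Birkhoff theorem in the following form; see \cite{Gui,LeC2}. Let $h$ be a homeomorphism of a closed annulus, isotopic to the identity, such that every essential simple loop meets its image. If a lift of $h$ moves the two boundary lines in opposite directions, then this lift has a fixed point.

\begin{lemma}\label{lem:twist}
Theorem~\ref{thm:surface} holds if there is a twisted curve.
\end{lemma}

\begin{proof}[\bf Proof of Lemma~\ref{lem:twist}]
The kernel of the projection $\cG_\gamma\to\ZZ$ is generated by $\sigma$. So $\cG_\gamma\cong\ZZ^2$, with a basis $\sigma$, $(m,F)$ where $m\ge1$, and $F$ has two different translation numbers. For each reduced fraction $p/q$ strictly between them, with $q\ge1$, put
\[
g=g_{p/q}=(mq,\sigma^{-p}F^q).
\]
This is a primitive element of $\cG_\gamma$. It moves the boundary lines in opposite directions, and its only fixed points on $\partial D$ are $\sigma^\pm$.

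Let $h$ be the map of $A$ induced by $g$. Suppose that an essential simple loop is disjoint from its image. We may take it smooth and interior. Since $h^*\lambda-\lambda$ is exact on $\Int A$, the annulus between the two loops has zero area, which is impossible. Hence $g$ has a fixed point in the interior of the strip.

Identify the strip with $\RR\times[0,1]$ and $\sigma$ with the unit translation. The vector field $g(x)-x$ descends to $A$ and is horizontal and nonzero on $\partial A$. If $dg$ had trace less than $2$ at every fixed point, this field would have a finite nonempty set of zeros, all of index $+1$. But their indices must sum to zero. So $g$ has a fixed point $\tilde x_{p/q}$ with trace at least $2$. Let $x_{p/q}\in\Int\Sigma$ be its projection.

It remains to determine the periods and to distinguish the orbits. The elements of $\cG$ that exchange $\sigma^+$ and $\sigma^-$, if there are any, all act by conjugation on the abelian group $\cG_\gamma$ as the same involution $\iota$. Since $\iota(\sigma)=\sigma^{-1}$ and any two of the $g_{p/q}$ are linearly independent, $\iota$ fixes at most one of them. We discard that fraction.

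The stabilizer of $\tilde x_{p/q}$ in $\cG$ is generated by an element $g'=(j,F')$, where $j$ is the minimal period of $x_{p/q}$. As $g$ is a power of $g'$, the two commute, and $g'$ preserves $\{\sigma^\pm\}$. It does not exchange the two points, since $\iota(g)\ne g$. Thus $g'\in\cG_\gamma$, and $g'=g$ by primitivity. So $x_{p/q}$ has minimal period $mq$, and its orbit is positive.

If two fractions give the same orbit, the corresponding generators are conjugate in $\cG$. The conjugating element preserves $\{\sigma^\pm\}$, so the generators are equal or exchanged by $\iota$. Each orbit therefore comes from at most two fractions. The number of reduced fractions in a nonempty open interval with denominator at most $n/m$ grows quadratically in $n$, and the lemma follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:surface}}

\begin{proof}[\bf Proof of Theorem~\ref{thm:surface}]
Suppose that the conclusion fails. For a finite invariant set $X\subset\Int\Sigma$, let $\Sigma_X$ be obtained by replacing each point of $X$ with its circle of directions. Then $f$ lifts to a smooth diffeomorphism $f_X$, which satisfies the hypotheses of the theorem but not its conclusion. By Lemmas~\ref{lem:entropy} and~\ref{lem:twist}, $f_X$ has zero entropy and no twisted curve.

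\medskip\noindent\textbf{Step 1: the mapping class of $f_X$ has finite order.}
Here isotopies need not fix the boundary pointwise. Zero entropy excludes pseudo-Anosov pieces. So some $f_X^k$ is isotopic to a product of nonzero powers of Dehn twists along disjoint interior geodesics. Suppose that a geodesic $\gamma$ occurs in this product. Consider the two complementary regions of the lifted twisting annuli which are adjacent to the annulus around $\tilde\gamma$. Each is fixed pointwise by one lift of the product, and each has limit points other than $\sigma^\pm$. The corresponding lifts $F_1,F_2$ of $f_X^k$ belong to $\cG_\gamma$ and have fixed points on opposite boundary lines of the strip. They satisfy $F_1=\sigma^eF_2$ with $e\ne0$. So $\gamma$ is twisted, a contradiction. Hence the product is empty.

\medskip\noindent\textbf{Step 2: $f$ has finitely many interior periodic points.}
Let $k$ be the order of the mapping class of $f$. By Nielsen's realization theorem, $f_X$ is isotopic to a periodic diffeomorphism. Collapsing the new circles gives a periodic homeomorphism $\psi$ of $\Sigma$ which is isotopic to $f$ and equals $f$ on $X$. If $\psi^j\neq\mathrm{id}$, its fixed points are isolated and have index $1$, so their number is the Lefschetz number $\Lef(f^j)$. Since $\Lef(f^k)=\chi(\Sigma)<0$, we get $\psi^k=\mathrm{id}$. Thus $f_X^k$ is isotopic to the identity, and $\psi$ has order exactly $k$. As $X$ is arbitrary, every interior periodic point has period dividing $k$, and at most $\sum_{0<j<k}|\Lef(f^j)|$ of them have smaller period.

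Let $x\in X$ have period $k$, and let $\gamma$ be the boundary circle over $x$. Some lift of $f_X^k$ fixes the limit set pointwise. Since $\gamma$ is not twisted, this lift has translation number zero on $\tilde\gamma$, and so has a fixed point there. This means that $df^k(x)$ preserves a ray, so the orbit of $x$ is positive. There are only finitely many such orbits, since otherwise the conclusion of the theorem would hold.

\medskip\noindent\textbf{Step 3: the contradiction.}
Put $F=f^k$ and collapse each boundary component of $\Sigma$ to a point. We obtain a homeomorphism $\bar F$ of a closed surface $\bar\Sigma$, isotopic to the identity and with finitely many periodic points. It preserves the finite nonatomic measure defined by $d\lambda$, which has full support.

If $\bar\Sigma$ is a sphere, then $\bar F$ has at least three fixed points, because $\chi(\Sigma)<0$. By Franks~\cite{Fr1,Fr2}, an area- and orientation-preserving homeomorphism of $S^2$ with three fixed points has infinitely many periodic points.

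If $\bar\Sigma$ has positive genus, a theorem of Le Calvez~\cite{LeC1} (see also \cite{GLP}) gives infinitely many periodic points, provided that the measure has rotation vector zero for some isotopy from the identity. To check this, take a smooth isotopy $F_t$ of $\Sigma$ from the identity to $F$. Every class in $H^1(\bar\Sigma;\RR)$ is represented by a closed form $\omega$ with compact support in $\Int\Sigma$. Let $g(x)$ be the integral of $\omega$ along $t\mapsto F_t(x)$. Then $dg=F^*\omega-\omega$ and $g|_{\partial\Sigma}=0$. The rotation vector evaluates on $\omega$ to
\[
\int_\Sigma g\,d\lambda=\int_\Sigma(\omega-F^*\omega)\wedge\lambda=\int_\Sigma F^*\omega\wedge(F^*\lambda-\lambda)=0,
\]
since $F^*\lambda-\lambda$ is exact. In both cases we have a contradiction.
\end{proof}

\section{Proof of Theorem~\ref{thm:section}}

In this section a \emph{link} is a finite union of simple periodic orbits, and (co)homology has real coefficients.

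\subsection{Homology classes of invariant measures}
For a link $K$, let $M_K$ be the compact manifold obtained by replacing each component with its torus of normal directions. The flow extends smoothly to $M_K$. Near $\gamma\subset K$ we use tubular coordinates $(\tau,z)\in\RR/\ZZ\times\CC$, with $d\tau(R)=1/\cA(\gamma)$ on $\gamma=\{z=0\}$ and $d\lambda>0$ on the disks $\tau=\mathrm{const}$. Put $\theta=\arg z/2\pi$. The trajectories on the boundary torus solve an equation
\begin{equation}\label{eq:torus}
d\theta/d\tau=q(\tau,\theta),
\end{equation}
and $\rho=\lim\theta(\tau)/\tau$ is the same for all solutions. Let $m_\gamma\in H_1(M_K)$ be the class of the $\theta$-circle, and let $\ell_\gamma$ be the class of the $\tau$-circle plus $\rho\,m_\gamma$. For a simple orbit $\gamma\not\subset K$, let $\ell_\gamma$ be its usual class in $H_1(M_K)$.

Let $\mathcal M$ be the compact convex set of invariant probability measures on $M$. For $\mu\in\mathcal M$, define $[\mu]_K\in H_1(M_K)$ by
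\begin{equation}\label{eq:class}
y([\mu]_K)=\int_{M\setminus K}\beta(R)\,d\mu+\sum_{\gamma\subset K}\mu(\gamma)\frac{y(\ell_\gamma)}{\cA(\gamma)},
\end{equation}
where $\beta$ is a smooth closed form on $M_K$ representing $y\in H^1(M_K)$. The right side equals $\int\beta(R)\,d\hat\mu$ for every invariant lift $\hat\mu$ of $\mu$ to $M_K$. A limit of invariant lifts is an invariant lift, so the affine map $\mu\mapsto[\mu]_K$ is continuous. For $K\subset\Lambda$, the natural map $H_1(M_\Lambda)\to H_1(M_K)$ sends $[\mu]_\Lambda$ to $[\mu]_K$ and $\ell_\gamma$ to $\ell_\gamma$. The measure carried by a simple orbit $\gamma$ has class $\ell_\gamma/\cA(\gamma)$.

By Poincar\'e--Lefschetz duality, there is $b\in H^1(M_K)$ with prescribed values $b(m_\gamma)=a_\gamma$ and $b(\ell_\gamma)=n_\gamma$ for all $\gamma\subset K$ if and only if
\begin{equation}\label{eq:duality}
\sum_{\gamma\subset K}(a_\gamma\ell_\gamma-n_\gamma m_\gamma)=0\quad\text{in }H_1(M_K).
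\end{equation}

We call $\mu\in\mathcal M$ \emph{unlinked} if $[\mu]_K=0$ for every link $K$. We will show that no such measure exists, and deduce the following.

\begin{prop}\label{prop:positive}
There are a link $K$ and a class $y\in H^1(M_K)$ such that $y([\mu]_K)>0$ for every $\mu\in\mathcal M$.
\end{prop}

\subsection{Holomorphic curves and the support of an unlinked measure}
Let $P_L$ be the union of the periodic orbits of period at most $L$. It is compact. Let $s$ be the first coordinate on $\RR\times M$ and $\pi$ the projection to $M$. Fix an $\RR$-invariant almost complex structure $J$ with $J\partial_s=R$ which preserves $\ker\lambda$ and is compatible with $d\lambda$ there.

We use Gromov compactness for currents in dimension four. If $J_n\to J$ smoothly, then a sequence of proper $J_n$-holomorphic curves whose areas are uniformly bounded on each compact set has a subsequence converging to a proper $J$-holomorphic curve with multiplicities. The convergence holds as currents and locally in the Hausdorff sense, and no genus bound is needed. See \cite[Proposition~3.3]{Tau2} and \cite[Section~2.4]{Hu1}, and \cite[Section~6.4]{HT} and \cite{CH} for varying $J_n$.

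\begin{lemma}\label{lem:curve}
There is $L>0$ with the following property. For every $x_0\in M\setminus P_L$ there are a connected Riemann surface $C$ without boundary and a proper $J$-holomorphic map $v:C\to\RR\times M$ through $(0,x_0)$ such that:
\begin{itemize}
\item[(1)] for each compact orbit segment $I$, the set $v^{-1}(\RR\times I)$ is discrete;
\item[(2)] $\pi\circ v$ is proper over $M\setminus P_L$;
\item[(3)] there are a link $K\subset P_L$ and an exhaustion of $C$ by compact subsurfaces $C_n$ such that every neighborhood of $K$ contains $\pi v(\partial C_n)$ for large $n$.
\end{itemize}
\end{lemma}

\begin{proof}[\bf Proof of Lemma~\ref{lem:curve}]
The embedded contact homology of $(M,\ker\lambda)$ contains a class on which the $U$-map does not vanish, and the spectral invariant of this class depends continuously on the contact form; see \cite{CH,Hu1}. Take $L$ larger than its value at $\lambda$. Choose nondegenerate forms $\lambda_n\to\lambda$ with the same kernel, points $x_n\to x_0$ not on their periodic orbits, and generic adapted $J_n\to J$. By the definition of $U$, there is a $J_n$-holomorphic curve through $(0,x_n)$ whose positive ends have total action at most $L$. Stokes' theorem gives the bounds
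\begin{equation}\label{eq:energy}
\int d\lambda\le L,\qquad\int_{\{a<s<b\}}ds\wedge\lambda\le L(b-a)
\end{equation}
for these curves, with $\lambda_n$ in place of $\lambda$. Both integrands are nonnegative and their sum is the area form. A subsequence therefore converges to a proper $J$-holomorphic curve through $(0,x_0)$ satisfying \eqref{eq:energy}. Let $v$ parametrize an irreducible component through this point.

A proper holomorphic curve on which $d\lambda$ vanishes is a union of surfaces $\RR\times(\text{trajectory})$. If it satisfies \eqref{eq:energy}, these trajectories have total duration at most $L$, so they form a link in $P_L$. Since $x_0\notin P_L$, the curve $v$ is not of this kind, and (1) follows by unique continuation.

If $s_n\to\pm\infty$, the $d\lambda$-area of the translate of $v$ by $-s_n$ tends to zero on compact sets. So a subsequence of these translates converges locally in the Hausdorff sense to the product of $\RR$ with a link in $P_L$, possibly empty. This proves (2). For (3), fix one such subsequence of regular values $s_n^\pm$ for each sign, and put $C_n=v^{-1}([s_n^-,s_n^+]\times M)$.
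\end{proof}

From now on we fix this $L$, and put $P=P_L$ and $O=M\setminus P$.

\begin{prop}\label{prop:support}
For every $x_0\in O$ there are a link $K$ and $y\in H^1(M_K)$ such that $y([\mu]_K)>0$ whenever $\mu\in\mathcal M$ and $x_0\in\supp\mu$. In particular, every unlinked measure is supported in $P$.
\end{prop}

\begin{proof}[\bf Proof of Proposition~\ref{prop:support}]
Take $v$, $K$ and $C_n$ from Lemma~\ref{lem:curve}. We write $c\cdot C$ and $c\cdot C_n$ for the intersection numbers of a path $c$ with $\pi\circ v$ and with its restriction to $C_n$. The product of $\RR$ with a trajectory is holomorphic. Hence every intersection of a trajectory with $\pi\circ v$ counts positively.

\medskip\noindent\textbf{Step 1: the class $y$.}
For large $n$, intersection with $C_n$ defines a class on the complement of a fixed tubular neighborhood of $K$, and hence a class $y_n\in H^1(M_K)$. For each fixed loop $c$ in $M\setminus K$, property (3) gives $y_n(c)=c\cdot C_n$ for large $n$. If $c\subset O$, this number is eventually $c\cdot C$, by (2). If $c$ is a periodic orbit, it is nonnegative.

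The image of $H_1(O)$ in $H_1(M_K)$ is finite-dimensional, so the restriction of $y_n$ to it is eventually constant. The orbits in $P\setminus K$ have bounded length in the compact manifold $M_K$, so they represent only finitely many classes. Thus, for one sufficiently large $n$, the class $y=y_n$ satisfies
\begin{equation}\label{eq:y}
y(c)=c\cdot C\ \text{ for all loops }c\subset O,\qquad y(\ell_\gamma)\ge0\ \text{ for all }\gamma\subset P\setminus K.
\end{equation}

Let $\beta$ be a smooth closed form on $M_K$ representing $y$. The set $Z=\pi v(C)\cap O$ is closed in $O$ and meets each compact orbit segment in a finite set. So it is null for every invariant measure. By \eqref{eq:y}, there is a continuous function $G:O\setminus Z\to\RR$ such that
\begin{equation}\label{eq:G}
\int_c\beta=c\cdot C+G(c(1))-G(c(0))
\end{equation}
for every path $c$ in $O$ with endpoints outside $Z$.

The function $G$ is bounded near each point of $O$. Indeed, the point lies in the interior of a compact flow box in $O$ whose bottom and top miss $Z$. All orbit segments from bottom to top have the same intersection number $k$ with $C$. Their initial subsegments have intersection number between $0$ and $k$, and \eqref{eq:G} gives the bound.

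\medskip\noindent\textbf{Step 2: $y(\ell_\gamma)\ge0$ for $\gamma\subset K$.}
If $\gamma$ is not isolated in $P$, its measure is a limit of measures of orbits in $P\setminus K$. The claim then follows from \eqref{eq:y} and continuity.

Otherwise, take a closed tubular neighborhood $V$ with $V\cap P=\gamma$, and suppose that $y(\ell_\gamma)<0$. The integral of $\beta$ over orbit segments of some fixed duration is then less than $-1$ on the torus over $\gamma$, and hence near it. After shrinking $V$, we find $c_1,c_2>0$ such that $\int\beta\le c_1-c_2t$ on every orbit segment of duration $t$ in $V\setminus\gamma$. By \eqref{eq:G},
\begin{equation}\label{eq:drift}
G(\phi^tx)-G(x)\le c_1-c_2t
\end{equation}
for such segments with endpoints outside $Z$.

The flow preserves volume. So there are points $x\in V\setminus(\gamma\cup Z)$, arbitrarily close to $\gamma$, which are recurrent in both time directions. The forward orbit of such a point leaves $V$, since otherwise \eqref{eq:drift} would contradict the boundedness of $G$ near $x$. By recurrence, the backward orbit leaves $V$ too. We obtain arbitrarily long orbit segments in $V\setminus\gamma$ with both endpoints on $\partial V$. Shorten them slightly so that their endpoints miss $Z$. Since $G$ is bounded near the compact set $\partial V\subset O$, this contradicts \eqref{eq:drift}.

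\medskip\noindent\textbf{Step 3: strict positivity.}
Let $x_0\in\supp\mu$. By \eqref{eq:y} and Step~2, the restriction of $\mu$ to $P$ contributes a nonnegative amount to \eqref{eq:class}. Choose an orbit segment through $x_0\in Z$ with endpoints outside $Z$. Let $t$ be its duration and $x_1\in\supp\mu$ its initial point. The function $I(x)=\phi^{[0,t]}(x)\cdot C$ is defined and nonnegative $\mu$-almost everywhere on $O$, and $I\ge1$ near $x_1$.

By \eqref{eq:G}, the function $G\circ\phi^t-G$ is bounded above. So its Birkhoff averages converge almost everywhere in $[-\infty,\infty)$, to a function with the same integral. By recurrence the limit is zero. Integrating \eqref{eq:G} now gives
\[
t\int_O\beta(R)\,d\mu=\int_OI\,d\mu>0.\qedhere
\]
\end{proof}

\subsection{An inequality between action and linking}

\begin{prop}\label{prop:action}
Let $K$ be a link, and let $b\in H^1(M_K)$ satisfy $b(m_\gamma)>0$ for all $\gamma\subset K$. Let $\kappa\ge0$, and suppose that $b(\ell_\gamma)\le\kappa\cA(\gamma)$ for every simple periodic orbit $\gamma$, including those in $K$. Then
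\[
\sum_{\gamma\subset K}b(m_\gamma)\cA(\gamma)\le\kappa\vol(\lambda).
\]
\end{prop}

We use the elementary spectral invariants of Hutchings~\cite{Hu2,Hu4}. They assign numbers $c_k(\alpha)>0$, $k\ge1$, to each smooth contact form $\alpha$ on a closed three-manifold. These are invariant under diffeomorphisms and have the following properties.
\begin{itemize}
\item[(S1)] $c_k(\alpha)$ is a finite sum of periods of closed orbits, not necessarily simple.
\item[(S2)] $c_k(r\alpha)=rc_k(\alpha)$ for $r>0$, and $c_k(e^g\alpha)\ge c_k(\alpha)$ for $g\ge0$.
\item[(S3)] $c_k(\alpha)^2/k\to2\vol(\alpha)$ as $k\to\infty$.
\end{itemize}
We need to apply them to forms of class $C^1$. For such a form, a closed orbit means any closed integral curve of its continuous Reeb vector field.

\begin{lemma}\label{lem:weyl}
Let $\alpha$ be a $C^1$ contact form on a closed three-manifold $Y$, and let $\eta$ be a smooth $1$-form with $d\eta(R_\alpha,\cdot)=0$. Suppose that, as $\gamma$ ranges over the closed orbits,
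\begin{itemize}
\item[(1)] the finite sums of the numbers $\int_\gamma\alpha$ form a set of measure zero;
\item[(2)] the numbers $\int_\gamma\eta$ form a countable set;
\item[(3)] $\int_\gamma\eta\le\kappa\int_\gamma\alpha$.
\end{itemize}
Then $\int_Y\eta\wedge d\alpha\le\kappa\vol(\alpha)$.
\end{lemma}

\begin{proof}[\bf Proof of Lemma~\ref{lem:weyl}]
Let $\alpha_t$, $t\in[0,1]$, be a segment of smooth contact forms. Gray's theorem gives an isotopy with $\psi_t^*\alpha_t=e^{g_t}\alpha_0$ and $\dot g_t=\dot\alpha_t(R_{\alpha_t})\circ\psi_t$. So (S2) implies
\[
|\log c_k(\alpha_1)-\log c_k(\alpha_0)|\le\max_t\|(\alpha_1-\alpha_0)(R_{\alpha_t})\|_{C^0}.
\]
Hence $\log c_k$ extends to a locally Lipschitz function on the space of $C^1$ contact forms, with constants independent of $k$. Property (S3) persists because of this uniformity. Property (S1) persists by the Arzel\`a--Ascoli theorem: along a $C^1$ approximation the Reeb fields converge uniformly, and their periods are bounded away from zero.

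For small $t\ge0$, the form $\alpha+t\eta$ is contact and has the same closed orbits as $\alpha$, up to parametrization. So the Lipschitz function $c(t)=c_k(\alpha+t\eta)$ can be written as $A_t+tB_t$. Here $A_t$ lies in a fixed null set, $B_t$ lies in a fixed countable set, and $B_t\le\kappa A_t$. A Lipschitz function has zero derivative almost everywhere on the preimage of a null set. Applying this to $c(t)-tB$ for each possible value $B$, we get $c'(t)=B_t$ almost everywhere. Therefore
\[
\frac{d}{dt}\,\frac{c(t)}{1+\kappa t}=\frac{B_t-\kappa A_t}{(1+\kappa t)^2}\le0
\]
almost everywhere, and $c_k(\alpha+t\eta)\le(1+\kappa t)c_k(\alpha)$. By (S3), $\vol(\alpha+t\eta)\le(1+\kappa t)^2\vol(\alpha)$. Differentiating at $t=0$ proves the lemma.
\end{proof}

\begin{proof}[\bf Proof of Proposition~\ref{prop:action}]
We add a small multiple of $b$ to $\lambda$ and close up the result with solid tori.

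\medskip\noindent\textbf{Step 1: coordinates.}
Consider a component $\gamma$ of $K$, of period $T$. By the neighborhood theorem for transverse knots, there are tubular coordinates with $\lambda=H(d\tau+\pi|z|^2d\theta)$ and $H=T$ on $\gamma$. Replace $z$ by $\sqrt H\,z$ and put $u=\pi|z|^2$. Then
\begin{equation}\label{eq:model}
\lambda=H\,d\tau+u\,d\theta,\qquad\ker d\lambda=\RR X,\quad X=\partial_\tau+H_\theta\partial_u-H_u\partial_\theta.
\end{equation}
Since $\gamma$ is an orbit, $dH$ vanishes along it. Taylor's formula gives
\[
H=T-u\,q(\tau,\theta)+u^{3/2}E(\tau,\sqrt u,\theta),
\]
with $E$ smooth and $q$ as in \eqref{eq:torus}. Represent $b$ by a smooth closed form $\beta$ on $M_K$ which equals $a\,d\theta+e\,d\tau$ near each boundary torus. The constants depend on the component, and satisfy $a=b(m_\gamma)>0$ and $e+a\rho=b(\ell_\gamma)\le\kappa T$.

\medskip\noindent\textbf{Step 2: inserting solid tori.}
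Fix a smooth function $w(\tau,r,\theta)$, for $-a\le r\le0$, such that:
\begin{itemize}
\item $w\le q(\tau,\theta)$, with equality near $r=0$;
\item $w$ is a constant $w_0$ for $r\le-a/2$;
\item $\int_{-a}^0w\,dr$ does not depend on $(\tau,\theta)$.
\end{itemize}
To obtain it, interpolate between $q$ and $w_0=\min q$, and then subtract a bump function of $r$ times a suitable nonnegative function of $(\tau,\theta)$.

For small $\delta>0$, attach the collar $-\delta a\le u\le0$ to $M_K$, using $u$ as a smooth coordinate across $u=0$. On the collar put
\[
H=T-\int_0^uw(\tau,r/\delta,\theta)\,dr,
\]
and extend $\lambda$ and $\beta$ by their formulas above. Then $H$ is $C^1$, and it is smooth off the torus $u=0$. Set $\alpha=\lambda+\delta\beta$. For $u\le-\delta a/2$ we have
\[
\alpha=(\mathrm{const}-w_0u')\,d\tau+u'\,d\theta,\qquad u'=u+\delta a.
\]
Collapse the $\theta$-circles at $u'=0$, with $\sqrt{u'/\pi}\,e^{2\pi i\theta}$ as a coordinate. The collar becomes a solid torus, and $\alpha$ is smooth near its core. Doing this for each component gives a closed manifold $Y$ with a $C^1$ form $\alpha$.

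Define a smooth form $\eta$ on $Y$ by $\eta=\beta$, except that for $u\le-\delta a/2$ we put
\[
\eta=a\chi(u)(d\theta-w_0\,d\tau)+(e+aw_0)\,d\tau.
\]
Here $\chi=0$ near $-\delta a$ and $\chi=1$ near $-\delta a/2$. On $M\setminus K$ we have $d\alpha=d\lambda$, $d\eta=0$ and $\alpha(R)=1+O(\delta)$, since $\beta(R)$ is bounded. On a new solid torus, $\ker d\alpha$ is spanned by the field $X$ of \eqref{eq:model}, and
\begin{equation}\label{eq:inside}
\alpha(X)=T+O(\delta),\qquad\eta(X)=e+aw,\qquad d\eta(X,\cdot)=0.
\end{equation}
So $\alpha$ is a contact form and $d\eta(R_\alpha,\cdot)=0$.

\medskip\noindent\textbf{Step 3: the closed orbits of $\alpha$.}
Since $du(X)=H_\theta=O(|u|)$, an integral curve which meets a torus $u=0$ stays in it. A closed orbit in $M\setminus K$ is a closed orbit of $\lambda$, and the integral of $\eta$ over it is the value of $b$ on it.

Consider a closed orbit in a new closed solid torus, of degree $n$ in $\tau$. If it is not the core, then $d\theta/d\tau=w\le q(\tau,\theta)$ along it. Comparison with \eqref{eq:torus} shows that the integer $\int w\,d\tau$ is at most $n\rho$. On the core, $\int w\,d\tau=nw_0\le n\rho$. In both cases \eqref{eq:inside} gives $\int\eta\le n(e+a\rho)\le n\kappa T$. This verifies (2) of Lemma~\ref{lem:weyl}, and also (3) with $\kappa+O(\delta)$ in place of $\kappa$.

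Condition (1) follows from the usual argument with Sard's theorem, as in~\cite{Iri}. On a torus $u=0$ the form $\alpha$ is closed, so the periods there form a countable set. Every other closed orbit lies where $\alpha$ is smooth. Take a small transverse coordinate disk, and let $\psi$ and $t$ be the return map and return time along this orbit. Since $\psi^*\alpha-\alpha=dt$, each fixed point $x$ of $\psi$ is a critical point of
\[
x\longmapsto t(x)+\int_{[\psi(x),x]}\alpha,
\]
with critical value $t(x)$. Countably many such functions account for all these orbits. A sum of their periods is thus a critical value of one of countably many smooth functions on products of disks. This proves (1).

The new solid tori have volume $O(\delta)$, and $\eta(R_\alpha)$ is bounded on them independently of $\delta$. Applying Lemma~\ref{lem:weyl} and letting $\delta\to0$, we obtain
\[
\int_{M_K}\beta\wedge d\lambda\le\kappa\vol(\lambda).
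\]
By Stokes' theorem, the left side equals $\sum_{\gamma\subset K}b(m_\gamma)\cA(\gamma)$.
\end{proof}

\subsection{Measures on orbits of bounded period}
To apply Proposition~\ref{prop:action} to a measure on $P$, we replace the measure by finitely many orbits. The error must be small for all links at once. For a link $\Lambda$, we measure it by the compact convex set
\[
B_\Lambda=\Bigl\{\sum_{\gamma\subset\Lambda}n_\gamma m_\gamma\ :\ |n_\gamma|\le\cA(\gamma)\Bigr\}\subset H_1(M_\Lambda).
\]

\begin{lemma}\label{lem:near}
Let $\gamma_0\subset P$ be a simple orbit and let $\eps>0$. There is an open tubular neighborhood $V$ of $\gamma_0$ such that every simple orbit $\gamma_1\subset P\cap V$ has degree $k\ge1$ in $V$ and satisfies
\[
k\,\ell_{\gamma_0}-\ell_{\gamma_1}\in\eps B_\Lambda\qquad\text{for every link }\Lambda.
\]
\end{lemma}

\begin{proof}[\bf Proof of Lemma~\ref{lem:near}]
We may assume that $\gamma_0$ is not isolated in $P$ and that $\gamma_1\ne\gamma_0$. Then some iterate of the return map of $\gamma_0$ has a nonisolated fixed point at $\gamma_0$. So the linearized return map is conjugate either to a rotation or to $\pm\exp Q$, where $Q$ is nilpotent and as small as we wish. Choose the normal frame so that the linearized flow is $e^{2\pi i\rho\tau}\exp(\tau Q)$, with $Q=0$ in the first case.

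Given $\delta>0$, we thus find a tube $|z|\le r$ on which $0<d\tau(R)\le2/\cA(\gamma_0)$ and the trajectories solve an equation $dz/d\tau=F(\tau,z)$ with $\|D_zF-2\pi i\rho\|\le\delta$. Any two distinct solutions in this tube satisfy
\begin{equation}\label{eq:angle}
\Bigl|\frac{d}{d\tau}\arg(z-z')-2\pi\rho\Bigr|\le\delta.
\end{equation}
Let $V=\{|z|<r'\}$ with $r'<r/2$. The orbit $\gamma_1$ is a braid with strands $z_1(\tau),\dots,z_k(\tau)$, where $1\le k\le2L/\cA(\gamma_0)$. Consider the circle-valued function
\[
\Theta=\frac1{2\pi}\sum_{j=1}^k\bigl(\arg(z-z_j(\tau))-\arg z\bigr).
\]
By \eqref{eq:angle}, $|d\Theta(R)|\le\eps/2$ if $\delta$ is small in terms of $\eps$, $L$ and $\cA(\gamma_0)$. On $r/2\le|z|\le r$, the function $\Theta$ has a real branch which tends to zero uniformly as $r'\to0$. Multiply this branch by a fixed cutoff function of $|z|$. For small $r'$, we obtain a closed form $\eta$ on $M_{\gamma_0\cup\gamma_1}$, equal to $d\Theta$ for $|z|\le r/2$ and to zero outside the tube, with
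\[
|\eta(R)|\le\eps,\qquad\eta(m_{\gamma_1})=1,\qquad\eta(m_{\gamma_0})=-k.
\]
Let $\Lambda'=\Lambda\cup\gamma_0\cup\gamma_1$. The pullback of $\eta$ to $M_{\Lambda'}$ vanishes on all other meridians, and $|\eta(\ell_\gamma)|\le\eps\cA(\gamma)$ for every $\gamma$. So \eqref{eq:duality} gives the assertion for $\Lambda'$. The map $H_1(M_{\Lambda'})\to H_1(M_\Lambda)$ sends $B_{\Lambda'}$ into $B_\Lambda$, which proves the lemma.
\end{proof}

\begin{prop}\label{prop:none}
No measure supported in $P$ is unlinked.
\end{prop}

\begin{proof}[\bf Proof of Proposition~\ref{prop:none}]
Suppose that $\mu$ is such a measure. Let $T_0>0$ be the least period of the flow, and fix $\eps>0$. Write $\gamma_x$ for the simple orbit through $x\in P$. For $V$ open, the set $\{x\in P:\gamma_x\subset V\}$ is invariant and open in $P$. By compactness, there are distinct orbits $\gamma_1,\dots,\gamma_r$ and a partition of $P$ into invariant Borel sets $E_i$, such that $E_i$ lies in the neighborhood of $\gamma_i$ given by Lemma~\ref{lem:near}. For $x\in E_i$, let $k(x)$ be the degree of $\gamma_x$ in that neighborhood. Put
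\[
a_i=\int_{E_i}\frac{k(x)}{\cA(\gamma_x)}\,d\mu,\qquad\text{so that}\qquad\sum_ia_i\cA(\gamma_i)\ge\frac{T_0}{L}.
\]
For every link $\Lambda$ we have $\int\ell_{\gamma_x}/\cA(\gamma_x)\,d\mu=[\mu]_\Lambda=0$. Integrating the conclusion of Lemma~\ref{lem:near} therefore gives
\begin{equation}\label{eq:small}
\sum_ia_i\ell_{\gamma_i}\in\frac{\eps}{T_0}B_\Lambda.
\end{equation}

Let $K$ be the union of the $\gamma_i$ with $a_i>0$, and let $\Lambda\supset K$. By \eqref{eq:small} and \eqref{eq:duality}, there is $b\in H^1(M_\Lambda)$ which vanishes on the meridians of $\Lambda\setminus K$ and satisfies
\begin{equation}\label{eq:b}
b(m_{\gamma_i})=a_i\quad(\gamma_i\subset K),\qquad|b(\ell_\gamma)|\le\frac{\eps}{T_0}\cA(\gamma)\quad(\gamma\subset\Lambda).
\end{equation}
Those meridians span the kernel of the surjection $H_1(M_\Lambda)\to H_1(M_K)$, so $b$ is a class on $M_K$.

Let $W\subset H_1(M_K)$ be spanned by the meridians of $K$ and the classes $\ell_\gamma$ of all simple orbits. Finitely many of these classes span $W$. Once $\Lambda$ contains the corresponding orbits, the functionals on $W$ satisfying \eqref{eq:b} form a nonempty compact set, which decreases as $\Lambda$ increases. So some $b\in H^1(M_K)$ satisfies \eqref{eq:b} for all simple orbits $\gamma$. Proposition~\ref{prop:action} now gives $T_0/L\le\eps\vol(\lambda)/T_0$. This is false for small $\eps$.
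\end{proof}

\subsection{Proof of Theorem~\ref{thm:section}}

\begin{proof}[\bf Proof of Proposition~\ref{prop:positive}]
The compact sets $\{\mu\in\mathcal M:[\mu]_K=0\}$ decrease as $K$ increases. By Propositions~\ref{prop:support} and~\ref{prop:none}, their intersection is empty. So one of them is empty. For that $K$, the compact convex set $\{[\mu]_K:\mu\in\mathcal M\}$ misses the origin, and some linear functional is positive on it.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:section}]
We use the Schwartzman--Fried--Sullivan criterion as formulated in~\cite{CDHR}. It gives a $\partial$-strong Birkhoff section whenever there are a link $K$ and $y\in H^1(M\setminus K)$ such that $y$ is positive on every invariant probability measure on $M\setminus K$, and every $\gamma\subset K$ has positive rotation number relative to $y$. That rotation number is a positive multiple of $y(\ell_\gamma)$. So both conditions follow from Proposition~\ref{prop:positive}.
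\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

We work on $M_K$, where the return map is smooth up to the boundary.

\begin{proof}[\bf Proof of Theorem~\ref{thm:main}]
Take $K$ and $y$ from Proposition~\ref{prop:positive}. By enlarging $K$ and pulling back $y$, we may assume that $K$ has at least three components. The condition on $y$ is open and invariant under positive scaling, so we may take $y$ integral and primitive.

Let $\beta_0$ be a closed form on $M_K$ representing $y$. The function $\beta_0(R)$ has positive integral for every invariant probability measure on $M_K$. So, for large $t$, the cohomologous form $\beta=\frac1t\int_0^t(\phi^s)^*\beta_0\,ds$ satisfies $\beta(R)>0$ everywhere. It defines a fibration $M_K\to\RR/\ZZ$ with connected fibers, which restricts to a fibration of each boundary torus. A fiber $\Sigma$ has at least three boundary components, so $\chi(\Sigma)<0$.

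The return map $f$ and the return time $h>0$ are smooth on the compact surface $\Sigma$. The pullback of $\lambda$ to $\Sigma$ is smooth, $d\lambda$ is an area form on $\Int\Sigma$, and $f^*\lambda-\lambda=dh$. Thus Theorem~\ref{thm:surface} applies. Distinct interior orbits of $f$ of period at most $n$ give distinct simple Reeb orbits of period at most $n\max h$, with conjugate linearized return maps. The theorem follows.
\end{proof}

\section{Proof of Theorem~\ref{thm:sharp}}

We start from an integrable twist map and replace its resonant circles, one at a time, by chains of pendulum islands with very little twist.

Let $f$ be an area-preserving diffeomorphism of $\CC$. A \emph{twist region} of period $m$ is an open annulus $A$ such that $A,\dots,f^{m-1}(A)$ are disjoint, $f^m(A)=A$, and
\[
f^m(r,\theta)=(r,\theta+\rho(r))
\]
in area-preserving coordinates $(r,\theta)\in I\times\RR/\ZZ$ on $A$, with $\rho$ bounded and $\rho'$ nowhere zero. A circle in $A$ on which $\rho$ equals a reduced fraction $p/q$ is \emph{resonant}, of period $mq$.

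We call $f$ \emph{admissible} if it is given with finitely many twist regions whose orbits are disjoint, and outside these orbits it has only finitely many periodic orbits, each nondegenerate together with its iterates. We call the latter orbits \emph{isolated}. Let $W_f(n)$ be the number of isolated orbits of period at most $n$, plus twice the number of resonant circles of period at most $n$.

\begin{lemma}\label{lem:break}
Let $f$ be admissible, let $\Gamma$ be a resonant circle, and let $\delta>0$. There is an admissible $f'$, arbitrarily $C^\infty$-close to $f$ and equal to $f$ outside an arbitrarily small neighborhood of $\Gamma$, with the following properties. The circle $\Gamma$ is replaced by two isolated orbits of the same period. The other resonant circles persist, with their periods. All further resonant circles have period greater than $1/\delta$, and $W_{f'}(n)\le W_f(n)+2\delta n^2$ for all $n$.
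\end{lemma}

\begin{proof}[\bf Proof of Lemma~\ref{lem:break}]
After translating and possibly reversing $r$, we have $\Gamma=\{r=0\}$, $\rho(0)=p/q$ and $\rho'>0$. Put
\[
h(r)=\int_0^r(\rho-p/q),\qquad H=h(r)+\eps\chi(r)\sin^2(\pi q\theta),
\]
where $\chi\ge0$ has small support and equals $1$ near $0$. Let $\phi_H^t$ be the flow of $\dot\theta=H_r$, $\dot r=-H_\theta$. It commutes with the rotation $S$ of $\theta$ by $p/q$. Define $f'=f\circ\phi_h^{-1}\circ\phi_H^1$ on $A$, and $f'=f$ elsewhere. Then $(f')^m=S\circ\phi_H^1$ on $A$.

For small $\eps>0$ we have $H_{rr}>0$ on $A$, and $\chi=1$ on $\{H\le\eps\}$. The critical points of $H$ are $q$ minima and $q$ saddles. They give one elliptic and one hyperbolic orbit of period $mq$. The level $H=\eps$ contains no other periodic point.

The two components of $\{H>\eps\}$ are foliated by level curves which are graphs over the $\theta$-circle. The period $\Pi(E)$ of the flow on the level $H=E$ satisfies
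\[
\Pi(E)=\int_0^1\frac{d\theta}{|H_r|},\qquad\Pi'(E)=-\int_0^1\frac{H_{rr}}{|H_r|^3}\,d\theta<0,
\]
and tends to infinity as $E\to\eps$. In action-angle coordinates these components are therefore twist regions, with rotation numbers $p/q\pm1/\Pi(E)$. Together they take each value in $\rho(I)\setminus\{p/q\}$ exactly once.

The set $\{H<\eps\}$ consists of $q$ disks, permuted cyclically by $(f')^m$. On one of them use the coordinates $\xi=\operatorname{sign}(r)\sqrt{h(r)}$ and $\zeta=\sqrt\eps\sin(\pi q\theta)$, so that $H=\xi^2+\zeta^2$. Write the even part of $dr/d\xi$ as $g(\xi^2)$, where $g$ is smooth, positive and independent of $\eps$. Differentiating the enclosed area gives the period
\[
\Pi(E)=\frac1{2\pi q}\int_0^{2\pi}\frac{g(E\cos^2t)}{\sqrt{\eps-E\sin^2t}}\,dt,\qquad0\le E<\eps.
\]
The $E$-derivative of the integrand is at least
\[
(\eps-E\sin^2t)^{-1/2}\bigl(c_1\eps^{-1}\sin^2t-c_2\cos^2t\bigr),
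\]
with $c_1,c_2>0$ independent of $\eps$. The first factor increases with $\sin^2t$, so its integral against $\sin^2t$ is at least its integral against $\cos^2t$. Hence $\Pi'>0$ for small $\eps$.

So the disk minus its center is a twist region of period $mq$. Up to sign, its rotation numbers $q/\Pi(E)$ fill the interval $(0,\delta')$, where $\delta'=q^2\sqrt\eps/g(0)$. Choose $\eps$ so that $\delta'$ is irrational and less than $\delta$. Then the elliptic orbit and its iterates are nondegenerate. Fractions in $(0,\delta)$ have denominator greater than $1/\delta$, and at most $\delta n^2$ of them have denominator at most $n$. This proves the lemma.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:sharp}]
On $\CC$ put $u=\pi|z|^2$ and $\theta=\arg z/2\pi$. Let $f_0(u,\theta)=(u,\theta+\rho(u))$, where $\rho$ is an irrational constant for $u\le1/3$, is an irrational constant $\rho_*>0$ for $u\ge2/3$, and has $\rho'>0$ in between. This map is admissible, and $W_{f_0}(n)\le C_0n^2$ for some $C_0$.

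Obtain $f_{j+1}$ from $f_j$ by applying Lemma~\ref{lem:break} to a resonant circle of least period, with $\delta=2^{-j}$ and with support away from the isolated orbits. Then $W_{f_j}(n)\le(C_0+4)n^2$. The least period $n_j$ of a resonant circle of $f_j$ tends to infinity, since only finitely many circles of any given period are ever created. For $k<n_j$, all fixed points of $f_j^k$ are nondegenerate. So their number is constant on a $C^1$-neighborhood of $f_j$, among maps equal to $f_0$ for $u\ge2/3$.

Take the successive perturbations so small that $f_j$ converges smoothly to an area-preserving diffeomorphism $f$ lying in all these neighborhoods. Each isolated orbit of each $f_j$ is an orbit of $f$ with the same linearization, and $f$ has no other periodic orbit. Thus $f$ is nondegenerate and has infinitely many periodic orbits, of which at most $(C_0+4)n^2$ have period at most $n$.

Compactly supported area-preserving diffeomorphisms of an open disk are Hamiltonian. So $f$ is the time-one map, with the signs of \eqref{eq:model}, of a Hamiltonian $H(\tau,z)$ which is $1$-periodic in $\tau$ and equals $-\rho_*u$ for $u\ge1$. Consider the ellipsoid
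\[
\{(z_0,z)\in\CC^2:\pi|z_0|^2+\rho_*\pi|z|^2=B\},
\]
with $B$ large and $\tau=\arg z_0/2\pi$. Its standard contact form is $(B-\rho_*u)\,d\tau+u\,d\theta$. Replace it by
\[
\lambda=(B+H)\,d\tau+u\,d\theta.
\]
This form is standard for $u\ge1$, and it is contact because $B+H-uH_u>0$. The orbit $\{z_0=0\}$ is elliptic, with irrational rotation number $1/\rho_*$. Every other orbit meets the disk $\tau=0$, where the return map is $f$ and the return time is bounded below by a positive constant. Hence $\lambda$ has the required properties.
\end{proof}

\end{document}
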